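\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\essmin}{\operatorname{ess.min}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
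\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Variation of canonical height and a sharp gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an abelian scheme of relative dimension $g$ over a curve of Euler characteristic $-\chi<0$, defined over $\Qbar$. We show that the canonical heights of $2g+1$ independent sections, measured against the height on the generic fiber, are simultaneously below an explicit multiple of $1/\chi$ in only finitely many fibers. The number of sections and the order in $\chi$ are both optimal. For a reduced triple of sections of an elliptic surface, the constant in the Bogomolov-type theorem of DeMarco and Mavraki then depends only on the genus of the base. For elliptic surfaces we also bound the number of exceptional fibers, already for two sections, by a polynomial in the degrees, with no dependence on arithmetic heights or on the field of definition.
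\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a smooth projective curve of genus $g_B$ over $\Qbar$, and let $B^0$ be the complement of a finite set $S$, with
$$\chi:=2g_B-2+|S|>0.$$
Let $A\to B^0$ be an abelian scheme of relative dimension $g$, with a symmetric and relatively ample line bundle. We write $\hh_A$ for the N\'eron-Tate height over $\Qbar(B)$ and $\hh_t$ for the N\'eron-Tate height on the fiber $A_t$. Sections $P_1,\dots,P_r$ have a Gram matrix $G$ for $\hh_A$, with diagonal entries $\hh_A(P_i)$, and their specializations have a Gram matrix $G_t$ for $\hh_t$. We call the sections {\em independent} if $G$ is positive definite. When $A$ has no isotrivial factor, this is linear independence over $\bZ$.

For a section $P$ of positive height on an elliptic surface, DeMarco and Mavraki proved that $t\mapsto\hh_t(P_t)$ is the height of a semipositive adelic line bundle on $B$ with self-intersection zero \cite[Theorem 1.1]{DM1}. They deduced that for a non-special section $P$ of a product of elliptic surfaces,
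\begin{equation}\label{DM}
\{t\in B^0(\Qbar):\hh_t(P_t)<c\}\ \text{ is finite for some } c=c(A,P)>0
\end{equation}
\cite[Theorem 1.4]{DM1}. This extended the theorems of Masser and Zannier on torsion parameters, such as \cite{MZ}. The line bundle has since been constructed for all abelian schemes \cite{YZ2, Ca}, and K\"uhne extended \eqref{DM} to subvarieties of any dimension in products of elliptic families \cite{Ku}. For one fixed elliptic surface, DeMarco and Mavraki showed how $c$ varies with the sections, up to an inexplicit factor depending on the surface \cite{DM2}. These results give neither a value for $c$ nor a bound for the size of the set.

In this article we show that, given enough sections, the gap is controlled by the topology of the base. No splitting of $A$ is needed. Below, $\essmin f$ is the supremum of the numbers $c$ for which $\{t: f(t)<c\}$ is finite.

\begin{theorem}\label{gap}
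Let $A\to B^0$ be any abelian scheme of relative dimension $g$ over $\Qbar$. For any $r>2g$ independent sections,
$$\essmin\ \tr(G^{-1}G_t)\ \ge\ \frac{(r-2g)^2}{32\,g^2(r+2)}\cdot\frac1\chi .$$
For three sections of an elliptic surface, the bound is $1/(160\chi)$.
\end{theorem}

In particular \eqref{DM} holds for the section $(P_1,\dots,P_r)$ of $A^r$, even if $A$ is simple. One may take any $c$ less than this bound times the least eigenvalue of $G$.

\begin{remark}
The condition $r>2g$ cannot be weakened, for any $g$. Indeed, let $B$ be an elliptic curve with complex multiplication, let $|S|=1$, and let $A$ be the constant family with fiber $B^g$. The group $\operatorname{Hom}(B,B^g)$ supplies $2g$ independent sections, and $G_t=0$ at every torsion point $t$. The order $1/\chi$ cannot be improved either: an \'etale base change of degree $n$ multiplies both $G$ and $\chi$ by $n$ and leaves $G_t$ unchanged.
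\end{remark}

Call an independent triple {\em reduced} if $G_{11}G_{22}G_{33}\le2\det G$. By Minkowski's reduction theory, every independent triple becomes reduced after applying a matrix in $\mathrm{GL}_3(\bZ)$.

\begin{cor}\label{absolute}
Let $E\to B$ be a non-isotrivial elliptic surface over $\Qbar$, and let $P_1,P_2,P_3$ be a reduced triple of sections. Then
$$\hh_t(P_{1,t})+\hh_t(P_{2,t})+\hh_t(P_{3,t})\ \ge\ 10^{-13}\,(g_B+1)^{-6}$$
for all but finitely many $t\in B(\Qbar)$.
\end{cor}

So over $\mathbb{P}^1$ a single constant serves for all such surfaces and triples, of every degree. Our second theorem counts the exceptions, and it needs only two sections.

\begin{theorem}\label{count}
There are effective absolute constants $c_0,\kappa>0$ with the following property. Let $E\to B$ be a non-isotrivial elliptic surface over $\Qbar$ with independent sections $P,Q$, and put
$$d=\max\{2,\ \deg j,\ \hh_E(P),\ \hh_E(Q)\},\qquad \phi(t)=\frac{\hh_t(P_t)}{\hh_E(P)}+\frac{\hh_t(Q_t)}{\hh_E(Q)}.$$
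Then at most $d^\kappa$ parameters with smooth fiber satisfy $\phi(t)\le c_0\essmin\phi$.
\end{theorem}

\begin{cor}\label{torsion}
{\rm(1)} If the right-hand side in Corollary \ref{absolute} is multiplied by $c_0/4$, there are at most $d^\kappa$ exceptions with smooth fiber, where $d=\max_i\{2,\deg j,\hh_E(P_i)\}$.

{\rm(2)} Two independent sections of a non-isotrivial elliptic surface over $\bC$ are simultaneously torsion in at most $d^\kappa$ smooth fibers, with $d$ as in Theorem \ref{count}.
\end{cor}

Base change shows that the number in (2) can grow linearly with $d$. Binyamini gave polynomial bounds for the Masser-Zannier problem which also involve the arithmetic height of the sections and the degree of their field of definition \cite{Bi}. For powers of a constant elliptic curve, uniform polynomial bounds are due to David and Philippon \cite{DP2}.

\begin{remark}
Three things are not proved here. Zhang's conjecture \cite{Zh2} predicts \eqref{DM} for a {\em single} non-torsion section of a simple family with $g\ge2$, and Theorem \ref{gap} does not reach that case. For two sections of a non-isotrivial elliptic surface, we do not obtain a gap depending only on $\chi$. Finally, Theorem \ref{count} does not treat sections of two non-isogenous surfaces.
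\end{remark}

\medskip\noindent{\bf Comments and credits.}
Deriving explicit Bogomolov constants from the Hodge index theorem goes back to Zhang. For curves in their Jacobians see \cite{LSW} and the genus-independent bound of Wilms \cite{Wi}. Our test functions are the coordinates of a Gauss map, a device modeled on the eigenvalue estimate of Yang and Yau \cite{YY}. The underlying $1$-form was studied in \cite{CDMZ, UU}. The plan of bounding a height by local energies at degenerate places comes from DeMarco, Krieger, and Ye \cite{DKY}. Section \ref{sec:arch} uses Bost's slope method, together with pairs of points as in the Ullmo-Zhang argument.

\section{Adelic line bundles on the base}

\subsection{Preliminaries}
Fix a number field $K$ over which all the data are defined. Its absolute values extend the usual ones on $\bQ$ and have weights $n_v=[K_v:\bQ_v]/[K:\bQ]$. We write $B_v^{an}$ for the analytification over $\bC_v$, and we normalize $dd^c\log|z|=\delta_0$. The Dirichlet energy is
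$$\cD(f)=\int df\wedge d^cf.$$
At an archimedean place it equals $\frac1{2\pi}\int|\nabla f|^2$, and a {\em test function} is a bounded smooth function on $B^0(\bC)$ of finite energy. At a finite place, a test function is a continuous function that is piecewise smooth on a finite metrized subgraph of $B_v^{an}$ and locally constant off it. There $df_1\wedge d^cf_2$ denotes the product of the slopes times the length measure.

\subsection{Variation of canonical height: the line bundles}
We use the following results. The general statement is in \cite[Chapters 5 and 6]{YZ2}. The elliptic case is \cite[Theorem 1.1 and the proof of Proposition 4.3]{DM1}, together with \cite[\S3]{DM2}.

\begin{theorem}\label{known}
To each section $R$ of $A$ is attached a nef adelic $\bQ$-line bundle $\Mb_R$ on $B^0$, depending quadratically on $R$. It has degree $\hh_A(R)$ and height function $\hh_t(R_t)$, and $\Mb_R^2\ge0$. At an archimedean place, its curvature $\mu_{R,v}$ is the pullback of the Betti form and has mass $\hh_A(R)$.

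If $g=1$, then $\Mb_R$ is a semipositive adelic $\bQ$-line bundle on $B$ with continuous metrics, and $\Mb_R^2=0$. Its height is non-negative on $B(\Qbar)$ and vanishes at the multiplicative fibers.
\end{theorem}

We extend $R\mapsto\Mb_R$ quadratically to real combinations of sections. For a positive combination $\Lb$ of these bundles, of positive degree, Zhang's inequalities give
\begin{equation}\label{Zhang}
\essmin h_{\Lb}\ge\frac{\Lb^2}{2\deg L},\qquad\text{and, if $g=1$,}\qquad \essmin h_{\Lb}\le\frac{\Lb^2}{\deg L}.
\end{equation}
See \cite[Theorem 1.10]{Zh1} and \cite[Theorem 5.3.3]{YZ2}; real coefficients are handled by approximation.

Given independent sections, choose an orthonormal basis $X_1,\dots,X_r$ of their real span. Let $\Mb_{ij}$ be the value of the associated bilinear map at $(X_i,X_j)$, and put
$$\Mb=\sum_i\Mb_{ii},\qquad \Nb_{ij}=\Mb_{ij}-\frac{\delta_{ij}}r\,\Mb .$$
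Then $\Mb$ has degree $r$ and height function $\tr(G^{-1}G_t)$, and each $\Nb_{ij}$ has degree $0$.

\subsection{Variation of canonical height: local energies}
Let $\Nb$ be one of the $\Nb_{ij}$, with curvature $\nu_v$ at $v$. Define
$$\cE_v(\Nb)=\sup_f\Big(2\int f\,d\nu_v-\cD(f)\Big),$$
where $f$ runs over the test functions. Scaling $f$ shows that
\begin{equation}\label{CS}
\Big|\int f\,d\nu_v\Big|^2\le\cE_v(\Nb)\,\cD(f).
\end{equation}

\begin{proposition}\label{Hodge}
We have $\sum_vn_v\,\cE_v(\Nb)\le-\Nb^2$. The sum is over the archimedean places in general, and over all places if $g=1$.
\end{proposition}

\begin{proof}
An integrable adelic line bundle of degree $0$ on $B$ has non-positive self-intersection, by the Hodge index theorem \cite{YZ1}. The same holds on $B^0$: approximate by models, correct their degrees by multiples tending to $0$ of a fixed bundle, and pass to the limit. Twisting $\Nb$ by functions $f_v$ at finitely many places, we get
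$$\Nb^2+\sum_vn_v\Big(2\int f_v\,d\nu_v-\cD(f_v)\Big)\le0 .$$
This applies first to smooth functions of compact support and to model functions. They need not be Galois invariant, since averaging over conjugates preserves the integral and does not increase the energy. Every test function is a bounded pointwise limit of such functions, with convergence of the energy. At archimedean places this uses that punctures have zero capacity.
\end{proof}

\section{The Gauss map}

In this section we prove Theorem \ref{gap} and Corollary \ref{absolute}. At an archimedean place, the curvatures of the $\Mb_{ij}$ form a matrix that has rank at most $2g$ at each point, while its integral is the identity. We detect this discrepancy with test functions whose energy is bounded in terms of $\chi$.

\subsection{The energy of the Gauss map}
Fix an archimedean place. Locally on $B^0(\bC)$, let $\tau$ be a normalized period matrix and put $y=\Im\tau$. A section $R$ has a holomorphic logarithm $z_R=a_R+\tau b_R$, with $a_R$ and $b_R$ real. Set
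\begin{equation}\label{alpha}
\alpha_R=dz_R-d\tau\,b_R=da_R+\tau\,db_R .
\end{equation}
This is a global smooth $(1,0)$-form with values in $\operatorname{Lie}A$, linear in $R$. We give $\operatorname{Lie}A$ the metric $y^{-1}$ of the polarization. The Betti form pulls back to
$$\mu_R={}^tda_R\wedge db_R=\tfrac i2\,{}^t\alpha_R\wedge y^{-1}\overline{\alpha_R}.$$

Let $\rho\,|dt|$ be the complete metric of curvature $-1$ on $B^0(\bC)$; it has area $2\pi\chi$. We use it to measure $1$-forms, and we write $\alpha_i=\alpha_{X_i}$. For $\beta\ge0$ define
$$\gamma^\beta_{ij}=\frac{\langle\alpha_i,\alpha_j\rangle}{\beta+\sum_k|\alpha_k|^2}.$$
For $\beta=0$ this is defined almost everywhere with respect to the curvature of $\Mb$.

\begin{proposition}\label{energy}
For every $\beta>0$,
$$\sum_{i,j}\big(\cD(\Re\gamma^\beta_{ij})+\cD(\Im\gamma^\beta_{ij})\big)\le8\chi.$$
\end{proposition}

\begin{proof}
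Write $\alpha_R=f\,dt$. Since $\alpha_R-\overline{\alpha_R}=2iy\,db_R$, we have $f_{\bar t}=\frac1{2i}\tau'y^{-1}\bar f$. The Schwarz lemma for the Siegel disc bounds the operator norm of $y^{-1/2}\tau'y^{-1/2}$ by $\rho$. Hence the nowhere vanishing section
$$s=(\alpha_1,\dots,\alpha_r,\sqrt\beta)\quad\text{of}\quad(\Omega^1\otimes\operatorname{Lie}A)^{\oplus r}\oplus\mathcal O$$
satisfies $|\nabla_{\bar t}s|\le\frac\rho2|s|$, where $\nabla$ is the Chern connection. The bundle $\operatorname{Lie}A$ is dual to the Hodge bundle, so it is Griffiths seminegative. The curvature $\Theta=[\nabla_t,\nabla_{\bar t}]$ is therefore at most that of $\Omega^1$, which is $\rho^2/2$.

Put $e=s/|s|$ and $p=\langle\nabla_{\bar t}e,e\rangle$, so that $\langle\nabla_te,e\rangle=-\bar p$. Let $V$ and $V'$ be the components of $\nabla_te$ and $\nabla_{\bar t}e$ orthogonal to $e$. Differentiating $p$ and $-\bar p$ and subtracting gives
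$$2\Re p_t=\langle\Theta e,e\rangle+|V'|^2-|V|^2 .$$
Now $p=q-u_{\bar t}$, where $u=\log|s|$ and $q=\langle\nabla_{\bar t}s,s\rangle/|s|^2$. Both $|q|$ and $|V'|$ are at most $\rho/2$. Therefore
\begin{equation}\label{Bochner}
|V|^2+|V'|^2\le\rho^2-2\Re q_t+2u_{t\bar t}.
\end{equation}

Integrate \eqref{Bochner} against cutoff functions that increase to $1$ and have uniformly bounded hyperbolic gradient and Laplacian. After integration by parts, the last two terms contribute at most a constant times the hyperbolic integral of $1+|u|$ over shrinking neighborhoods of the cusps. This tends to $0$, because $\log\sqrt\beta\le u\le|s|^2$, and $|s|^2$ is integrable by Theorem \ref{known}. So $\int(|V|^2+|V'|^2)\le2\pi\chi$.

The $\gamma^\beta_{ij}$ are the inner products of the first $r$ components of $e$. In a real direction, the part of $\nabla e$ parallel to $e$ is an imaginary multiple of $e$, and it does not affect them. It follows that $\sum|\nabla\gamma^\beta_{ij}|^2\le8(|V|^2+|V'|^2)$. Dividing by $2\pi$ gives the bound.
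\end{proof}

\subsection{Proofs of Theorem \ref{gap} and Corollary \ref{absolute}}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $v$ be archimedean, and let $\omega$ be the curvature of $\Mb$, of mass $r$. The curvature of $\Nb_{ij}$ is $\nu_{ij}=(\Re\gamma^0_{ij}-\delta_{ij}/r)\,\omega$. The matrix $\Re\gamma^0$ has trace $1$, and it is the Gram matrix of $r$ vectors in $\bR^{2g}$. The sum of the squares of its entries is thus at least $1/(2g)$. Hence
$$\lim_{\beta\to0}\sum_{i,j}\int\Re\gamma^\beta_{ij}\,d\nu_{ij}\ \ge\ r\Big(\frac1{2g}-\frac1r\Big)=\frac{r-2g}{2g}.$$
By \eqref{CS} and Proposition \ref{energy}, we get $\sum_{i,j}\cE_v(\Nb_{ij})\ge(r-2g)^2/(32g^2\chi)$. The archimedean weights add up to $1$, so Proposition \ref{Hodge} gives the same lower bound for $-\sum\Nb_{ij}^2$.

Now average the inequality $\Mb_X^2\ge0$ over a standard Gaussian vector $X$. This gives
$$0\le\sum_{i,j}\big(\Mb_{ii}\cdot\Mb_{jj}+2\Mb_{ij}^2\big)=\frac{r+2}r\,\Mb^2+2\sum_{i,j}\Nb_{ij}^2 .$$
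So $\Mb^2/(2r)\ge-\sum\Nb_{ij}^2/(r+2)$, and \eqref{Zhang} completes the proof.
\end{proof}

For the corollary we need an explicit form of the theorem of Hindry and Silverman \cite{HS}. We obtain it by their averaging argument.

\begin{lemma}\label{Lang}
Suppose the minimal elliptic surface $E$ has $s\ge1$ singular fibers and discriminant of degree $s\sigma$. Then $\hh_E(R)\ge s/(7776\,\sigma^5)$ for every non-torsion section $R$.
\end{lemma}

\begin{proof}
Choose an integer $J\in[2\sigma^2,3\sigma^2]$. We add up the local heights of the sections $12nR$, for $1\le n<J$, with weights $1-n/J$. The good places contribute non-negatively. Consider a bad place, where the discriminant has order $N$.

If the fiber is multiplicative, the local height of $12nR$ is at least $\frac N2B_2(nb)$, for some $b\in\frac1N\bZ$ independent of $n$. Here $B_2(x)=\sum_{m\ge1}\cos(2\pi mx)/(\pi m)^2$. The Fej\'er kernel is non-negative and equals $J$ at the integers, so the contribution is at least $(J/N-N)/24$. If the fiber is additive, then $12nR$ meets the identity component, and the contribution is at least $(J-1)N/24$, which is no smaller.

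Since $\sum(1-n/J)n^2\le J^3/12$ and $\sum1/N\ge s/\sigma$, we find
$$12J^3\,\hh_E(R)\ge(Js/\sigma-s\sigma)/24\ge s\sigma/24.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{absolute}]
Let $S$ be the set of singular fibers. We have $s=|S|\ge1$ and $\chi>0$, because $E$ is not isotrivial. The matrix $(G_{ij}/\sqrt{G_{ii}G_{jj}})$ has trace $3$ and determinant at least $1/2$, so its eigenvalues are at least $2/9$. Theorem \ref{gap} then gives
\begin{equation}\label{psi}
\essmin\sum_i\frac{\hh_t(P_{i,t})}{\hh_E(P_i)}\ge\frac1{720\chi}.
\end{equation}
Szpiro's inequality over function fields (see \cite{HS}) gives $s\sigma\le6(2g_B-2+2s)$, so $\sigma\le12(g_B+1)$. Also $\chi\le2s(g_B+1)$. By Lemma \ref{Lang},
\begin{equation}\label{numerics}
\frac{\min_i\hh_E(P_i)}{720\chi}\ge\frac{(g_B+1)^{-6}}{1440\cdot7776\cdot12^5}>10^{-13}(g_B+1)^{-6}.
\end{equation}
The corollary follows from \eqref{psi} and \eqref{numerics}.
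\end{proof}

\section{The height of the torsion parameters}

The rest of the article concerns Theorem \ref{count}. We attach two numbers to $(E,P,Q)$: an intersection number $\cI$, and the limiting height $\cH$ of the torsion parameters of $P$. Here we bound $\cH$ in terms of $1+\cI$. In Section \ref{sec:arch} we bound $\cI$ from below. In Section \ref{sec:proof} we show that a large number of small parameters would contradict these two bounds.

\subsection{Two sections: the set up}
The letter $C$ denotes effective absolute constants, which may change from line to line. We write $a\preceq b$, or $a=O^*(b)$, if $|a|\le d^Cb$.

Over an extension of $\Qbar(B)$ of degree at most $12$, the curve $E$ has a Legendre equation $\mathsf y^2=x(x-1)(x-\lambda)$. We then pass to the subfield generated by $\lambda$ and the coordinates of $P$ and $Q$, which has index at most $2d$. These steps multiply $\phi$ by a constant, and they cost a factor of at most $2d$ in the count. So, replacing $d$ by $12d$, we assume that $B$ is this last curve. Thus
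$$\deg\lambda,\ \hh_E(P),\ \hh_E(Q)\le d,\qquad B^0=\lambda^{-1}(Y),\qquad Y=\mathbb P^1\setminus\{0,1,\infty\}.$$
The standard comparisons of naive and canonical heights read
\begin{equation}\label{naive}
|h(x(R_t))-2\hh_t(R_t)|\le C\big(1+h(\lambda(t))\big),\qquad|\deg x(R)-2\hh_E(R)|\le Cd.
\end{equation}
So $B$ is birational to a curve of degree at most $Cd$, and $\chi\preceq1$. By Lemma \ref{Lang} and Hermite's inequality, the eigenvalues of $G$ lie between $d^{-C}$ and $2d$.

Put $\cI=\Mb_{11}\cdot\Mb_{22}$. A unit vector $X$ at angle $\theta$ from $X_1$ has
$$\Mb_X=\tfrac12\Mb+\cos2\theta\,\Nb_{11}+\sin2\theta\,\Nb_{12}.$$
Since $\Mb_X^2=0$ for all $\theta$, the three classes on the right are orthogonal, and
$$\Nb_{11}^2=\Nb_{12}^2=-\cI/2,\qquad\Mb_P\cdot\Mb_Q=\cI\det G .$$
Set $\cE_v=\cE_v(\Nb_{11})+\cE_v(\Nb_{12})$. Proposition \ref{Hodge} gives
\begin{equation}\label{sumE}
\sum_vn_v\,\cE_v\le\cI .
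\end{equation}
Let $\mu_v$ be the curvature of $\frac12\Mb$. It is a probability measure, and $\mu_{P,v}\le2d\,\mu_v$.

The section $P$ has infinitely many torsion parameters \cite{DM1}. Along a non-repeating sequence $t_n$ of them, $h_{\Lb}(t_n)\to\Lb\cdot\Mb_P/\hh_E(P)$ for every integrable $\Lb$ \cite[Lemme 6.1]{CLT}. The height of $\Mb_P$ vanishes at the zeros of $\lambda$, where the fibers are multiplicative. Hence
\begin{equation}\label{H}
\cH:=1+\lim_n h(\lambda(t_n))=1+\frac1{\hh_E(P)}\sum_vn_v\int\log^+|1/\lambda|_v\,d\mu_{P,v}.
\end{equation}

\begin{proposition}\label{height}
We have $\cH\preceq1+\cI$.
\end{proposition}

We first record how points of bounded height control the equation of a curve. The height of a polynomial is the projective height of its coefficients.

\begin{lemma}\label{equation}
Let $f_1,f_2\in\Qbar(B)$ have degree at most $D$, with $f_1$ non-constant. Let $F$ be irreducible with $F(f_1,f_2)=0$, and let $m$ be the larger of its partial degrees. Suppose that at more than $8D^3$ points both $f_i$ are finite and have height at most $H$, where $H\ge1$. Then $h(F)\le CmH$.
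\end{lemma}

\begin{proof}
The points give at least $n=8m^2+1$ distinct zeros of $F$. The polynomials of degree at most $4m$ in each variable form a space of dimension at least $2n$. By the absolute Siegel lemma \cite[Lemme 4.7]{DP1}, some nonzero $F^*$ in this space vanishes at $n$ of these zeros and has $h(F^*)\le CmH$. By B\'ezout's theorem $F$ divides $F^*$. Gelfond's inequality gives $h(F)\le h(F^*)+Cm$.
\end{proof}

\subsection{Near the cusp}
Let $\delta_v=1$ if $v\mid2\infty$, and let $\delta_v=0$ otherwise. Over the set $U_v=\{0<|\lambda|_v<e^{-C\delta_v}\}\subset B_v^{an}$, the family $E$ is a Tate curve with parameter $q=(\lambda/16)^2+\cdots$. The function
$$\ell=-\log|q|_v=2\log|1/\lambda|_v+O(\delta_v)$$
is positive and harmonic. A square root of $q$ is a coordinate on the $\lambda$-disc. So on the range $\ell>C\delta_v$, the function $\ell$ pushes $d\ell\wedge d^c\ell$ forward to $2\deg\lambda$ times Lebesgue measure.

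A section $R$ is locally an invertible analytic function $w$, taken modulo $q^\bZ$. Put $b_R=-\log|w|_v/\ell\in\bR/\bZ$ and $b=(b_P,b_Q)$. The local functions $\ell b_R$ are harmonic. For a smooth function $\Phi$, the chain rule therefore gives, at every place,
$$dd^c(\ell\,\Phi(b))=\ell\sum_{i,j\in\{P,Q\}}\Phi_{ij}(b)\,db_i\wedge d^cb_j,$$
where $\Phi_{ij}$ are the second partial derivatives. By Tate's formula, the N\'eron function of $R$ is $\frac12\ell b_R^2$, up to a harmonic function and the logarithm of the modulus of an analytic function. So $\mu_{R,v}=\ell\,db_R\wedge d^cb_R$ on $U_v$. Writing $\mu_{ij}$ for the polarized measures, we obtain
\begin{equation}\label{chain}
dd^c(\ell\,\Phi(b))=\sum_{i,j\in\{P,Q\}}\Phi_{ij}(b)\,\mu_{ij}.
\end{equation}

For $|q|_v^{1/2}\le|w|_v\le1$, Tate's series gives $x=u\,(w(1-w)^{-2}+u')$, with $\log|u|_v=O(\delta_v)$ and $|u'|_v\le e^{C\delta_v}|\lambda|_v$. With $\|\cdot\|$ denoting the distance to $\bZ$, it follows that
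\begin{equation}\label{median}
2\|b_R\|=\operatorname{median}\Big(0,\ \frac{\log|x(R)|_v}{\log|\lambda|_v},\ 1\Big)+O(\delta_v/\ell).
\end{equation}

Fix a smooth function $\omega:\bR\to[0,1]$ that is supported in $[\frac12,4]$ and equals $1$ on $[1,2]$. For $T>C\delta_v$, the function $\omega_T=\omega(\ell/T)$ has compact support in $U_v$, and $dd^c\omega_T$ has total variation $\preceq1/T$. Integrating \eqref{chain} by parts gives
\begin{equation}\label{parts}
\Big|\sum_{i,j}\int\omega_T\,\Phi_{ij}(b)\,d\mu_{ij}\Big|\preceq\sup_{\operatorname{supp}\omega_T}|\Phi(b)|.
\end{equation}
We use this in two ways to bound $m_v(T):=\mu_{P,v}\{T\le\ell\le2T\}$.

\begin{lemma}\label{decay1}
For all $T>0$ we have $m_v(T)\preceq\big((\cE_v+\delta_v)/T\big)^{1/12}$.
\end{lemma}

\begin{proof}
We may assume that $T>C(\cE_v+\delta_v)$. We claim that $b$ maps $\{\ell\ge T/2\}$ to within $O^*(\delta_v/T)$ of a union of $O^*(1)$ segments of length at most $1$ in $(\bR/\bZ)^2$.

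Each pair among $\lambda$, $x(P)$, $x(Q)$ satisfies a nonzero polynomial relation of degree $\preceq1$. At any point, the two largest terms of such a relation have equal absolute value, up to a factor $e^{O^*(\delta_v)}$. So the vector
$$\xi=(\log|\lambda|_v,\ \log|x(P)|_v,\ \log|x(Q)|_v)$$
satisfies three affine equations up to $O^*(\delta_v)$, drawn from a fixed list of length $\preceq1$. Their linear parts are nonzero integer vectors of size $\preceq1$, one in each coordinate plane. Two of them must be independent. Eliminating the constant term between these two, we see that $\xi$ lies within $O^*(\delta_v)$ of one of $O^*(1)$ planes through the origin.

Now divide by $\log|\lambda|_v$. If both of the resulting ratios lie in $[0,1]$, the claim follows from \eqref{median}. If not, \eqref{median} puts one coordinate of $b$ near $0$ or $\frac12$. The zeros and poles of $x(P)$ and $x(Q)$ are covered by continuity. This proves the claim.

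Let $0<\rho\le1$ with $\rho\ge\delta_v/T$. By the claim, there is a smooth function $\psi:(\bR/\bZ)^2\to[0,1]$ that equals $1$ on the image, with $\int\psi\preceq\rho$ and Sobolev norm $\|\psi\|_{H^3}\preceq\rho^{-5/2}$. Solve $\sum G_{ij}\Phi_{ij}=\psi-\int\psi$ by Fourier series. The Cauchy-Schwarz inequality gives
$$\|\Phi\|_\infty\preceq\|\psi\|_2\preceq\rho^{1/2},\qquad\|\Phi\|_{C^3}\preceq\rho^{-5/2}.$$
The test functions $\omega_T\Phi_{ij}(b)$ have energy $\preceq\rho^{-5}/T$. Each measure $\mu_{ij}-G_{ij}\mu_v$ is a combination of the curvatures of $\Nb_{11}$ and $\Nb_{12}$, with coefficients $\preceq1$. So \eqref{CS} and \eqref{parts} give
$$m_v(T)\preceq\int\omega_T\,\psi(b)\,d\mu_v\preceq\rho^{1/2}+\rho^{-5/2}(\cE_v/T)^{1/2}.$$
Let $\rho$ decrease to $((\cE_v+\delta_v)/T)^{1/6}$.
\end{proof}

Let $F$ be the irreducible polynomial with $F(\lambda,x(P))=0$, and let $c_k$ be its nonzero coefficients. Put $H_v=\delta_v+\max_{k,l}\log|c_k/c_l|_v$. We apply Lemma \ref{equation} to the torsion parameters of $P$, using \eqref{naive}. This gives $h(F)\preceq\cH$, and hence
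\begin{equation}\label{sumH}
\sum_vn_vH_v\preceq\cH .
\end{equation}

\begin{lemma}\label{decay2}
For all $T>0$ we have $m_v(T)\preceq(H_v/T)^2$.
\end{lemma}

\begin{proof}
We may assume that $T>d^CH_v$. At a point with $\ell\ge T/2$, the two largest terms of $F$ give a relation
$$k\log|\lambda|_v+l\log|x(P)|_v=O^*(H_v),$$
with integers $k,l$ of size $\preceq1$, not both zero. Our assumption on $T$ forces $l\ne0$. By \eqref{median}, $b_P$ is then within $O^*(H_v/T)$ of the set $W$ of rationals with denominator at most $d^C$. The points of $W$ are at mutual distance $\succeq1$. So the function $\Phi(b)=\frac12\dist(b_P,W)^2$ is smooth near the image of $\operatorname{supp}\omega_T$, with $\Phi_{PP}=1$ there. Apply \eqref{parts}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
Let $\Lambda\ge1$. We sum $T\,m_v(T)$ over $T\in2^\bZ$, using Lemma \ref{decay1} for $T<\Lambda H_v$ and Lemma \ref{decay2} for the other $T$. We obtain
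$$\int\log^+|1/\lambda|_v\,d\mu_{P,v}\preceq(\cE_v+\delta_v)^{\frac1{12}}(\Lambda H_v)^{\frac{11}{12}}+\frac{H_v}\Lambda\preceq\Lambda^{22}(\cE_v+\delta_v)+\frac{H_v}\Lambda .$$
By \eqref{sumE}, \eqref{H}, and \eqref{sumH}, it follows that $\cH\preceq\Lambda^{22}(1+\cI)+\cH/\Lambda$. Taking $\Lambda=d^C$ absorbs the last term.
\end{proof}

\section{Two sections at the archimedean places}\label{sec:arch}

Our goal in this section is the following bound.

\begin{proposition}\label{lower}
We have $\cI\succeq1$.
\end{proposition}

For two sections the matrix $\Re\gamma^0$ can have full rank, so the proof of Theorem \ref{gap} does not apply. We show instead that a small value of $\cI$ forces an integral combination of the Betti coordinates of $P$ and $Q$ to be almost constant on a set of definite mass. A determinant of theta functions then rules this out.

Suppose that $\cI\le\eps^8$, where $\eps$ is a large negative power of $d$, to be chosen last. The exponents hidden in $\preceq$ will not depend on $\eps$. Proposition \ref{height} gives $\cH\preceq1$. By the equidistribution of the torsion parameters of $P$ \cite[Corollary 1.2]{DM1}, we get $\sum_{v\mid\infty}n_v\int\log^+|j|_v\,d\mu_{P,v}\preceq1$. So there is a set of archimedean places, of total weight at least $\frac12$, at which
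\begin{equation}\label{good}
\cE_v\le4\eps^8\qquad\text{and}\qquad\int\log^+|j|_v\,d\mu_{P,v}\preceq1 .
\end{equation}

\subsection{An almost constant character}

\begin{lemma}\label{bubble}
At each place satisfying \eqref{good}, there is an open set $\Omega_v\subset B^0(\bC)$ with $\mu_{P,v}(\Omega_v)\ge\frac12$ and with the following properties. It carries a continuous basis of periods with $|\tau|\preceq1$ and $\Im\tau\ge\frac12$. There are integers $n_0\ne0$, $n_1$, $n_2$ of size $\preceq1$ such that
$$\varphi=n_0b_Q-n_1a_P-n_2b_P$$
maps $\Omega_v$ into an arc of $\bR/\bZ$ of length $\eps^{1/2}$.
\end{lemma}

\begin{proof}
We drop $v$ from the notation, and we use the following fact twice.

\smallskip
$(*)$ {\em Let $\Omega$ be a compact oriented surface with piecewise smooth boundary, and let $(f_1,f_2):\Omega\to(\bR/\bZ)^2$ be smooth. If the image of $\partial\Omega$ has length $L<1$, then $\int_\Omega df_1\wedge df_2$ is within $L^2$ of an integer.}
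\smallskip

\noindent Indeed, the boundary loops lift to closed loops in $\bR^2$. They can be capped off with total area at most $L^2$, and the result is an integral cycle.

\smallskip
{\em Step 1: the mass lies over the critical values of $\lambda$.} Put
$$\Gamma^\beta=(\gamma^\beta_{11}-\gamma^\beta_{22},\ 2\Re\gamma^\beta_{12},\ 2\Im\gamma^\beta_{12}).$$
Then $\Gamma=\Gamma^0$ is a unit vector, and $\Nb_{11}$ and $\Nb_{12}$ have curvatures $\Gamma_1\mu$ and $\Gamma_2\mu$. We test them against $\Gamma_1^\beta$ and $\Gamma_2^\beta$, using \eqref{CS} and Proposition \ref{energy}, and let $\beta\to0$. This gives
\begin{equation}\label{poles}
\int(1-\Gamma_3^2)\,d\mu\preceq\eps^4 .
\end{equation}

Away from the critical points of $\lambda$, write $\alpha_k=f_k\,d\tau$ and set $\eta=\frac12(f_1^2+f_2^2)\,d\tau$. This form does not depend on the basis of periods. From $\bar\partial f_k=\overline{\alpha_k}/(2iy)$ we get $d\eta=2\mu$. We also have
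$$|f_1^2+f_2^2|=(1-\Gamma_3^2)^{1/2}\,(|f_1|^2+|f_2|^2).$$

Let $\mathcal C\subset Y$ be the set of critical values of $\lambda$. By Riemann-Hurwitz, $|\mathcal C|\le\chi$. Give $Y$ its hyperbolic metric, and put $\varrho=\min\{1,\dist(\cdot,\mathcal C)\}$. This function is an increasing limit of $1$-Lipschitz functions $u$ with compact support in $Y\setminus\mathcal C$. For each such $u$, pulled back by $\lambda$, Stokes' theorem and \eqref{poles} give
$$2\int u\,d\mu=-\int du\wedge\eta\le\int(1-\Gamma_3^2)^{1/2}d\mu\preceq\eps^2.$$
Therefore $\mu\{\varrho\circ\lambda>\eps\}\preceq\eps$.

\smallskip
{\em Step 2: a domain with short boundary.} By \eqref{good}, half of the mass of $\mu_P$ lies where $\log^+|j|\preceq1$. We combine this with Step 1, and we change the sign of $X_2$ if necessary. We find a point $c\in\mathcal C$, whose reduced period $\tau_0$ satisfies $\Im\tau_0\preceq1$, with
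$$\mu_P\{\dist(\lambda,c)\le\eps,\ \Gamma_3>\tfrac12\}\succeq1 .$$
By the pigeonhole principle, there is an integer $k$ with $1\le k\le C\chi$ such that $\varrho>\eps$ on the annulus $k\eps\le\dist(\cdot,c)\le(k+1)\eps$. The injectivity radius of $Y$ at $c$ is $\succeq1$. So over the disc of radius $(k+1)\eps$ there is a continuous basis of periods, with $|\tau-\tau_0|\preceq\eps$.

Let $u_1$ be the pullback of a radial cutoff that falls from $1$ to $0$ across the annulus, with gradient at most $2/\eps$. Let $u_2$ be a smooth function of $\Gamma_3^\beta$ that rises from $0$ to $1$ on $[\frac14,\frac12]$. For small $\beta$, the product $u=u_1u_2$ satisfies
$$\cD(u)\preceq1,\qquad\mu\{0<u<1\}\preceq\eps,\qquad\mu_P\{u=1\}\succeq1 .$$
We measure lengths in the conformal pseudometric with area form $\mu$. By the coarea formula and Cauchy-Schwarz, there is a regular value $s\in(0,1)$ for which $\Omega=\{u\ge s\}$ has boundary of length $\preceq\eps^{1/2}$. By \eqref{alpha}, the four Betti coordinates of $P$ and $Q$ stretch lengths on $\Omega$ by a factor $\preceq1$.

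\smallskip
{\em Step 3: an integral relation.} We have $\Gamma_3>0$ on $\Omega$, and
$$|f_1-if_2|^2=(1-\Gamma_3)(|f_1|^2+|f_2|^2).$$
So \eqref{poles} gives $\|\alpha_1-i\alpha_2\|_{L^2(\Omega)}\preceq\eps^2$. In terms of $P$ and $Q$, this says that $\|\alpha_Q-\theta\alpha_P\|_{L^2(\Omega)}\preceq\eps^2$ for a complex number $\theta$ with $|\theta|\preceq1$. Replace $\tau$ by $\tau_0$ in \eqref{alpha} and take imaginary parts. We obtain real numbers $\theta_1,\theta_2$ of size $\preceq1$ with
$$\|db_Q-\theta_1\,da_P-\theta_2\,db_P\|_{L^2(\Omega)}\preceq\eps .$$
By $(*)$, the integrals over $\Omega$ of $da_P\wedge db_P$, $db_Q\wedge db_P$, and $da_P\wedge db_Q$ are within $O^*(\eps)$ of integers $n_0$, $n_1$, and $n_2$. The first integral is $\mu_P(\Omega)\succeq1$, so $n_0\ge1$. The displayed estimate gives $n_i=\theta_in_0+O^*(\eps)$ for $i=1,2$. Hence $\|d\varphi\|_{L^2(\Omega)}\preceq\eps$.

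\smallskip
{\em Step 4: concentration.} Divide $\bR/\bZ$ into $\lceil\eps^{-1/2}\rceil$ equal arcs, and cut $\Omega$ into their preimages under $\varphi$. By the coarea formula and Sard's theorem, we can rotate the arcs so that the pieces have piecewise smooth boundaries of total length $\preceq\eps^{1/2}$. By $(*)$, the distances from the $\mu_P$-masses of the pieces to $\bZ$ add up to $O^*(\eps)$. The masses themselves add up to $n_0+O^*(\eps)$. So one piece has mass at least $\frac12$, and we let $\Omega_v$ be its interior.
\end{proof}

\subsection{A determinant of theta functions}

\begin{lemma}\label{slope}
Let $A$ be a product of four elliptic curves $E_i$ over a number field, and let $L$ be the product principal polarization. Let $Z\ge1$, let $k\ge Z^2$ be an integer, and put $N=k^4$. Let $x_1,\dots,x_N$ be points at which no nonzero section of $L^k$ vanishes simultaneously.

Suppose that for a proportion $p$ of the complex embeddings there is a character $\Xi:A(\bC)\to\bR/\bZ$ that is not divisible by $k$, is $Z$-Lipschitz for the Riemann form, and satisfies $\|\Xi(x_n)\|\le\frac1{12}$ for all $n$. Then
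$$\frac{p\,k}{Z^2}\le C\Big(k\max_n\hh_L(x_n)+\log k+1+\sum_ih(j(E_i))\Big).$$
\end{lemma}

\begin{proof}
We use Bost's theorem on Moret-Bailly models \cite[Th\'eor\`eme 4.10]{Bo}. After a field extension, $H^0(A,L^k)$ with its $L^2$ norms underlies a Hermitian bundle of slope $-\frac12h_F(A)+\frac14\log(N/(2\pi)^4)$. Moreover, evaluation at $x_n$ is an integral map to a Hermitian line bundle of normalized degree $k\,\hh_L(x_n)$. The product formula for the determinant of the evaluation map gives
\begin{equation}\label{Bost}
-C\Big(1+\sum_ih(j(E_i))\Big)\le k\max_n\hh_L(x_n)+\frac1N\sum_{v\mid\infty}n_v\log\|\det\|_v .
\end{equation}

Fix an embedding, and write $A(\bC)=\bC^4/\Lambda$, with Riemann form $H$. Sections of $L^k$ are theta functions $\vartheta$, of norm $\|\vartheta\|(z)=|\vartheta(z)|e^{-\pi kH(z,z)/2}$. Apply the mean value inequality on an embedded ball of radius at most $k^{-1/2}$. It shows that a section of $L^2$ norm $1$ has supremum at most $S_v$, where
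$$\log S_v= C\Big(1+\log k+\sum_i\log^+|j(E_i)|_v\Big).$$
So $\|\det\|_v\le(NS_v)^N$.

Now suppose that $\Xi$ exists at this embedding. Then $\Xi(z)=\Im H(z,w)$ for some $w\in\Lambda\setminus k\Lambda$ with $|w|\le Z$. The operators
$$(U_u\vartheta)(z)=\vartheta(z+u)\,e^{-\pi kH(z,u)-\pi kH(u,u)/2},\qquad u\in\tfrac1k\Lambda,$$
act unitarily on $H^0(A,L^k)$, and they commute up to the scalars $e^{2\pi ik\Im H(u,u')}$. Take $u=w/k$. Since $w\notin k\Lambda$, the operator $U_u$ is conjugate to a nontrivial scalar multiple of itself, so its trace is $0$. At least a third of an orthonormal eigenbasis therefore has eigenvalue $e^{2\pi i\beta}$ with $\|\beta\|\ge\frac16$.

Let $\vartheta$ be such an eigenvector, and fix $z$. The entire function
$$\Psi(\zeta)=\vartheta(z+\zeta u)\,e^{-\pi k\left(H(z,z)+2\zeta H(z,u)+\zeta^2H(u,u)\right)/2}$$
satisfies $\Psi(\zeta+1)=e^{2\pi i\beta}\Psi(\zeta)$. On the line $\Im\zeta=s$, it is bounded by $S_v\exp(2\pi s\Im H(z,w)+\pi s^2|w|^2/k)$. We estimate each Fourier coefficient of $\Psi$ on the best such line, and obtain
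$$\|\vartheta\|(z)=|\Psi(0)|\le S_v\sum_{m\in\bZ}e^{-\pi k(m+\beta+\Xi(z))^2/Z^2}.$$
At each $x_n$ this is at most $CS_v\,e^{-\pi k/(144Z^2)}$. So at these embeddings
$$\|\det\|_v\le(CNS_v)^N\,e^{-\pi kN/(432Z^2)}.$$
Substituting the two bounds for $\|\det\|_v$ in \eqref{Bost} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
For $(t,t')\in B^0\times B^0$, consider the point
$$x=(P_t,Q_t,P_{t'},Q_{t'})\in E_t^2\times E_{t'}^2.$$
At the generic point of $B\times B$, the two curves are not isogenous and have no complex multiplication. So $x$ generates a Zariski dense subgroup there. Let $k$ be a multiple of $3$. By Philippon's zero estimate \cite{Ph}, no nonzero section of $L^k$ vanishes at all of the multiples $nx$ with $0\le n\le Ck^4$. Choose $N=k^4$ of these multiples with nonzero evaluation determinant. The determinant stays nonzero on a Zariski open set of pairs $(t,t')$.

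Let $(t,t')$ run through a generic sequence of pairs of torsion parameters of $P$. By Yuan's theorem \cite{Yu}, their Galois orbits equidistribute for the measure $\mu_{P,v}\times\mu_{P,v}/\hh_E(P)^2$. Also $\hh_t(Q_t)\to\cI\det G/\hh_E(P)$, and likewise for $t'$. So a pair far enough along the sequence has the following properties:
\begin{itemize}
\item the determinant is nonzero;
\item $\hh_L(x)\preceq\eps^8$ and $h(j(t))+h(j(t'))\preceq1$;
\item a proportion $\succeq1$ of the embeddings of $K(t,t')$ lie over a place $v$ satisfying \eqref{good} and send $(t,t')$ into $\Omega_v\times\Omega_v$.
\end{itemize}
At each of these embeddings, $\varphi(t)-\varphi(t')$ is the value at $x$ of a character $\Xi$ with Lipschitz constant $\preceq1$, and $\|\Xi(x)\|\le\eps^{1/2}$. If $k\ge d^C$, then $k>|n_0|$, so $\Xi$ is not divisible by $k$. If also $Ck^4\eps^{1/2}\le\frac1{12}$, then Lemma \ref{slope} applies and gives
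$$k\preceq k^9\eps^8+\log k .$$
We first take $k$ to be $3$ times a large power of $d$, and then $\eps$ to be a large negative power of $d$. This yields a contradiction. So $\cI>\eps^8$ for that value of $\eps$.
\end{proof}

\section{Proofs of Theorem \ref{count} and Corollary \ref{torsion}}\label{sec:proof}

\subsection{A specialization bound}
We need Silverman's specialization theorem with polynomial constants.

\begin{lemma}\label{Silverman}
All but $O^*(1)$ points $t\in B^0(\Qbar)$ satisfy $h(\lambda(t))\preceq\hh_t(P_t)+\cH$.
\end{lemma}

\begin{proof}
Let $n\preceq1$ be large enough that $f=x(nP)$ is non-constant. Let $F(\lambda,f)=0$ be the irreducible relation, with partial degrees $p_1$ and $p_2$. Applied to the torsion parameters of $P$, Lemma \ref{equation} gives $h(F)\preceq\cH$. By Habegger's theorem \cite[Theorem 1]{Ha}, every zero $(z_1,z_2)$ of $F$ satisfies
$$\frac{h(z_1)}{p_2}\le\frac{2h(z_2)}{p_1}+C\big(h(F)+p_1+p_2\big).$$
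Here $p_2/p_1=\deg\lambda/\deg f$. Away from the poles of $f$, we deduce from \eqref{naive} that
$$h(\lambda(t))\le\frac{2\deg\lambda}{\deg f}\Big(2n^2\hh_t(P_t)+C\big(1+h(\lambda(t))\big)\Big)+O^*(\cH).$$
Since $\hh_E(P)\succeq1$, we can choose $n\preceq1$ so that the coefficient of $h(\lambda(t))$ on the right is at most $\frac12$.
\end{proof}

\subsection{Counting the small parameters}

\begin{proof}[Proof of Theorem \ref{count}]
Put $e=\essmin\phi$. By \eqref{Zhang},
\begin{equation}\label{pair}
e\ge\frac{\Mb_P\cdot\Mb_Q}{2\,\hh_E(P)\,\hh_E(Q)} .
\end{equation}
The right side is $\succeq\cI$. So Propositions \ref{height} and \ref{lower} give $1\le\cH\preceq e$.

Let $D$ be a large power of $d$. The exponents hidden below do not depend on $D$. Choose multiples $P'$ of $P$ and $Q'$ of $Q$ with heights in $[D,4D]$. The functions $f_1=x(P')$ and $f_2=x(Q')$ then have degrees in $[D,9D]$. Let $F(f_1,f_2)=0$ be their irreducible relation. Its partial degrees $p_1$ and $p_2$ are within a factor $9$ of each other.

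Let $c_0\le1$, and suppose that $\phi(t)\le c_0e$. We discard the poles of $f_1$ and $f_2$, and the exceptions in Lemma \ref{Silverman}. For the remaining $t$ we have $h(\lambda(t))\preceq e$. By \eqref{naive}, both $f_1(t)$ and $f_2(t)$ have height at most
$$H=8c_0De+d^Ce,$$
and $H\ge1$. Assume that more than $8(9D)^3$ such parameters remain. Then Lemma \ref{equation} gives $h(F)\le Cp_2H$.

For all but finitely many roots of unity $\zeta$, the polynomial $F(\zeta,\cdot)$ has $p_2$ roots. Their heights add up to at most $h(F)+\log((p_1+1)(p_2+1))$. So there are infinitely many $t$ with
$$h(f_1(t))=0\qquad\text{and}\qquad h(f_2(t))\le CH.$$
At these points \eqref{naive} gives $\hh_t(P_t)\preceq(1+h(\lambda(t)))/D$. For large $D$, Lemma \ref{Silverman} then gives $h(\lambda(t))\preceq e$, with finitely many exceptions. Using \eqref{naive} once more, we get $2D\,\phi(t)\le CH+O^*(e)$. As this holds for infinitely many $t$,
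$$e\le C_1c_0\,e+O^*(e)/D$$
with an absolute constant $C_1\ge1$. This is false when $c_0=1/(2C_1)$ and $D$ is a large enough power of $d$. So the number of $t$ with $\phi(t)\le c_0e$ is at most $8(9D)^3+18D+O^*(1)$, which is bounded by $d^\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion}]
For (1), let $e_{ij}$ be the essential minimum of $\phi$ for the pair $(P_i,P_j)$. By the second inequality in \eqref{Zhang}, and by \eqref{pair}, the left side of \eqref{psi} is at most $\frac43\sum_{i<j}e_{ij}$. So some pair has $e_{ij}\ge\frac14\cdot\frac1{720\chi}$. Apply Theorem \ref{count} to this pair, and use \eqref{numerics}.

For (2), take any finite set of parameters at which both sections are torsion. The surface, the sections, and these parameters are defined over a finitely generated $\Qbar$-algebra. Specialize at a general $\Qbar$-point of its spectrum. The parameters remain distinct, their fibers remain smooth, and the sections remain torsion in them. The degree of $j$ is unchanged. So is $G$, since it is computed from intersection numbers on the minimal model. Now Theorem \ref{count} bounds the size of the set.
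\end{proof}

\end{document}
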